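\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\newcommand{\DD}{\mathbb{D}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\osc}{\operatorname{osc}}

\title{A spinodal point for the near-critical Ising field on the hyperbolic plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the scaling limit of the critical planar Ising model in a magnetic field $h$ on the hyperbolic plane. There is a threshold $h_c\in(0,\infty)$ such that the plus and minus states differ exactly when $|h|\le h_c$. For $-h_c\le h<0$ the plus state is therefore a false vacuum. Let $\Delta(h)$ be the decay rate of its correlations, that is, its lowest boundary scaling dimension. We prove that $\Delta(h)\ge1$ for all $h$ and that $\Delta(-h_c)=1$. So the false vacuum is lost at a point where a boundary operator is exactly marginal, as predicted for quantum field theories in anti-de Sitter space. The susceptibility diverges there at least as fast as $(h+h_c)^{-1/2}$. We also prove that $\Delta(h)/h^{8/15}$ converges, as $h\to\infty$, to the mass of the flat theory. The proofs use no integrability at $h\neq0$ and do not assume that $h$ is small.
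\end{abstract}
\maketitle

\section{Introduction}

The critical planar Ising model, perturbed by a magnetic field and sent to its scaling limit, is a Euclidean field theory \cite{CGN15,CGN16}. Camia, Jiang and Newman \cite{CJN} proved that on the flat plane it has a mass $m_*|h|^{8/15}$, with $0<m_*<\infty$. In this paper we put the same theory on the hyperbolic plane, where it also has a false vacuum. We show that the false vacuum survives up to a finite field strength and no further, and we compute its decay exponent at the threshold exactly. The exponent is $1$, the value at which a boundary operator is marginal. This confirms, for the Ising field theory, a general prediction about how boundary conditions are lost in anti-de Sitter space. We also show that $m_*$ is recovered from the hyperbolic theory when the curvature is sent to zero.

\subsection{Overview}

Zamolodchikov \cite{Zam89} predicted the particle spectrum of the magnetically perturbed Ising theory. A more recent approach to such spectra places a massive theory on hyperbolic space, which is Euclidean anti-de Sitter space \cite{CW90,PPTRV}. Translation along a geodesic then acts as a dilation of the boundary, and energies become scaling dimensions of boundary operators. When the radius of curvature is large, dimensions divided by the radius should approach masses. For the Ising theory on the hyperbolic plane, the thermal perturbation is a free fermion and was solved in \cite{DF04}. The magnetic perturbation was studied numerically in \cite{HMPV}.

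The approach requires one to follow a boundary condition from weak to strong coupling, and this is not always possible. It was argued in \cite{HMPV,LMR} that a boundary condition is lost when a boundary operator becomes marginal. On the hyperbolic plane this means that its dimension reaches $1$. The dimension is expected to approach $1$ like a square root, as it does when two fixed points annihilate \cite{KLSS,GRZ,LMPQZ}. The mechanism was found at large $N$ in two-dimensional models in \cite{CDJK}, where it is also conjectured to underlie confinement in Yang--Mills theory. We know of no proof of it for an interacting continuum theory at strong coupling.

In statistical mechanics the same question concerns the \emph{spinodal}, the point where a metastable phase ends. On $\mathbb Z^2$ a phase magnetized against the field is not a Gibbs state, and at low temperature it cannot be reached by continuing the free energy through $h=0$ either \cite{Isa84}. On nonamenable graphs at low temperature such Gibbs states do exist \cite{JS99}. On regular trees their endpoint can be read from a recursion \cite[Chapter 12]{Geo}. Here there is no recursion. Moreover the boundary condition and the field have opposite signs, so the GHS inequality \cite{GHS}, which is used throughout \cite{CJN}, does not apply to the false vacuum. We replace it by an inequality of Ding, Song and Sun \cite{DSS}.

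\subsection{Main results}

Let $\DD$ be the unit disc with the metric $\rho(z)|dz|$, where $\rho(z)=2/(1-|z|^2)$. Write $d$ and $\vol$ for the hyperbolic distance and area, $U(z,r)$ for the hyperbolic ball, and $U_N=U(0,N)$. Consider the critical Ising model on $\DD\cap a\mathbb Z^2$ with plus boundary condition, and put
\[
\phi^a(f)=\sum_x (a\rho(x))^{15/8}f(x)\sigma_x .
\]
By \cite{CGN15}, as $a\downarrow0$ this converges to a random field $\phi$ whose law $Q_0$ is invariant under hyperbolic isometries. Let $Q_u$ be the probability measure proportional to $e^{\phi(u)}Q_0$. For $h\in\mathbb R$, the \emph{plus state} is the monotone limit
\[
P_h^+=\lim_{N\to\infty}Q_{h1_{U_N}} .
\]
The \emph{minus state} $P_h^-$ is defined in the same way with minus boundary condition. Equivalently, it is the law of $-\phi$ under $P^+_{-h}$. Both states are invariant under isometries and reflection positive (Section \ref{secstates}).

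Define the magnetization $M(h)$ by $E_h^+\phi(f)=M(h)\int f\,d\vol$. Define the two-point function and the susceptibility of the plus state by
\[
G_h(d(z,w))=\Cov^+_h\bigl(\phi(1_{U(z,1)}),\phi(1_{U(w,1)})\bigr),\qquad
\chi(h)=\frac{\int_\DD G_h(d(0,w))\,d\vol(w)}{\vol(U_1)^2}.
\]
Reflection positivity shows that
\[
\Delta(h)=-\lim_{r\to\infty}r^{-1}\log G_h(r)\in[0,\infty]
\]
exists. It is the spectral gap of the generator of translations along a geodesic, that is, the lowest boundary scaling dimension.

\begin{theorem}\label{thmphase}
There is $h_c\in(0,\infty)$ such that $P_h^+\neq P_h^-$ if and only if $|h|\le h_c$. The function $M$ has a jump at $-h_c$.
\end{theorem}

The main result describes the false vacuum at its endpoint.

\begin{theorem}\label{thmmain}
We have $\Delta(h)\ge1$ for all $h\in\mathbb R$, and $M$ is continuous at every $h$ with $\Delta(h)>1$. Moreover $\Delta(0)=2$ and
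\[
\Delta(-h_c)=1 .
\]
There are $c,C\in(0,\infty)$ such that, for $0\le h+h_c\le c$ and $r\ge2$,
\begin{align}
&\Delta(h)\le 1+C\sqrt{h+h_c}, &&ce^{-\Delta(h)r}\le G_h(r)\le Ce^{-\Delta(h)r},\label{eqmain1}\\
&\chi(h)\ge c\,(h+h_c)^{-1/2}, &&M(h)-M(-h_c)\ge c\sqrt{h+h_c}.\label{eqmain2}
\end{align}
In particular $G_{-h_c}(r)\asymp e^{-r}$ and $\chi(-h_c)=\infty$.
\end{theorem}

By scaling, $h^{8/15}$ is the radius of curvature in units where the field strength is one. The next theorem is thus a flat-space limit. Here $m_*$ is the constant in \cite[Corollary 2]{CJN}.

\begin{theorem}\label{thmflat}
$\displaystyle\lim_{h\to\infty}\Delta(h)/h^{8/15}=m_*$.
\end{theorem}

\begin{remark}
The square-root bounds in \eqref{eqmain1} and \eqref{eqmain2} have the predicted order, but we do not prove the reverse bounds. We do not compute $h_c$, and we do not exclude further points of $(-h_c,0)$ at which $\Delta=1$. Theorem \ref{thmflat} concerns only the lowest mass and says nothing about the $E_8$ mass ratios.
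\end{remark}

\subsection{Description of the proof}

Area grows like $e^r$, so $\Delta<1$ would make the susceptibility infinite. A monotone function has a finite derivative almost everywhere, and this leads to $\Delta\ge1$. The main task is to show that a state with $\Delta>1$ survives a small decrease of the field. The difficulty is nucleation: $\Delta$ describes small fluctuations, whereas a false vacuum could be destroyed by a rare large droplet.

We therefore work with a worst-case quantity, the interaction free energy $\theta(A,B)$ between two half-planes that are frozen to plus or to minus. It is submultiplicative along geodesics. By the Ding--Song--Sun inequality it is at most its value for the critical model with no field, whatever the signs of the fields (Lemma \ref{lemuniform}). So even a half-plane of the true vacuum changes the law at a positive distance only by a bounded density.

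A frozen half-plane can be imitated by a strong field in a compact tube (Lemma \ref{lemwall}). This step uses the plus circuits of \cite{CJN}. Reflection positivity then shows that $\theta$ decays at exactly the rate $\Delta$ (Proposition \ref{propTheta}). In this way the spectral gap controls droplets of every size.

Finally we differentiate $\theta$ in the field. The derivative is a three-legged tree diagram, which converges when $\Delta>1$. A continuity argument shows that the state survives a change of order $(\Delta-1)^2$ in $h$ (Proposition \ref{propstab}). Since $M$ jumps at $-h_c$, this forces $\Delta(-h_c)\le1$ and gives the square-root bound. The last step is modelled on the tree-graph argument of Aizenman and Newman \cite{AN84} for percolation.

The published results that we use, apart from the FKG and GHS inequalities, are stated in the Appendix.

\section{Preliminary definitions and results}

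The constants $c,C\in(0,\infty)$ are universal unless a dependence is indicated. A \emph{half-plane} is a closed hyperbolic half-plane. A geodesic segment of length $R$ determines a \emph{pair} of half-planes at distance $R$: they are bounded by the perpendiculars at its endpoints and lie beyond them.

On the lattice, a closed set stands for the vertices within Euclidean distance $a$ of it. Two complementary half-planes then overlap in a set of vertices that separates the two sides. Lattice statements are meant for all sufficiently small $a$. The threshold for $a$ may depend on the sets involved, uniformly over compact families of them.

\subsection{The two states}\label{secstates}

A \emph{test function} is a bounded, compactly supported, Riemann integrable function on $\DD$. The lattice measure with plus boundary condition, reweighted by $e^{\phi^a(u)}$, is said to have \emph{field} $u$. Put
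\[
\zeta(x)=(a\rho(x))^{1/8}.
\]
Then $\phi^a(f)=\sum_x\zeta(x)^{15}f(x)\sigma_x$, and $\sum_x\zeta(x)^{16}k(x)$ is a Riemann sum for $\int k\,d\vol$.

By Theorems \ref{thmDSS} and \ref{thmRSW}, $\Cov(\sigma_x,\sigma_y)\le Ca^{1/4}|x-y|^{-1/4}$ in any field. So the variance of $\phi^a(f)$ is bounded independently of the field. If $|u|\le K$ on a ball containing a neighbourhood of the support of $f$, then the exponential moments of $\phi^a(f)$ are bounded in terms of $K$, $f$ and the ball. Indeed, by FKG and symmetry it suffices to take $f\ge0$, with plus boundary condition and field $K$ on the ball. Then GHS bounds $\log Ee^{\phi^a(f)}$ by the mean plus half the variance. Consequently Theorem \ref{thmCGN} extends to all test functions, and the lattice measure with field $u$ converges to $Q_u$. Convergence always means convergence of finite-dimensional distributions together with their exponential moments.

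The measures $Q_u$ are stochastically increasing in $u$. Hence $Q_{h1_\Omega}$ is monotone in the ball $\Omega$. It converges to $P_h^+$ as $D\to\infty$, uniformly over all balls $\Omega\supset U_D$. This shows that $P_h^+$ exists and is invariant under isometries. It satisfies FKG, increases with $h$, and dominates $P_h^-$. So $P_h^+=P_h^-$ if and only if their means agree, that is, $M(h)=-M(-h)$.

The lattice measure with field $h1_{U_N}$ is reflection positive in the real axis. Hence $P_h^+$ is reflection positive in every geodesic. Fix a half-plane, let $\mathsf r$ be the reflection in its boundary, and let $\tau_t$ be the translation into it along a perpendicular geodesic. The Osterwalder--Schrader construction \cite{OS73} gives a Hilbert space and an operator $\HH\ge0$ such that
\[
\langle F,e^{-t\HH}F'\rangle=E_h^+[(\mathsf rF)(\tau_tF')]
\]
for square-integrable functions $F,F'$ of the field in the half-plane. The Hilbert norm is at most the $L^2$ norm. In particular $G_h$ is a Laplace transform of a positive measure on $[2,\infty)$. Thus it is nonincreasing there, $\Delta(h)$ exists, and
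\begin{equation}\label{eqGupper}
G_h(r)\le Ce^{-\Delta(h)(r-2)},\qquad r\ge2 .
\end{equation}

The spectrum of $\HH$ on the orthogonal complement of the constants lies in $[\Delta(h),\infty)$. This is Simon's argument \cite{Sim73}. If $F$ is a Lipschitz function of finitely many $\phi(f_i)$ with $f_i\ge0$, then Newman's covariance inequality \cite{New80} bounds $\Cov(\mathsf rF,\tau_tF)$ by a multiple of $\sum_{i,j}\Cov(\mathsf r\phi(f_i),\tau_t\phi(f_j))$. Covering the supports by unit balls bounds this by $C_FG_h(t-C_F)$ for large $t$. Such functions $F$ are dense.

Theorem \ref{thmCHI} gives $M(0)>0$ and $G_0(r)\asymp e^{-2r}$. For $h\ge0$, GHS gives $G_h\le G_0$. Therefore
\begin{equation}\label{eqpositive}
\Delta(0)=2,\qquad \Delta(h)\ge2\quad\text{for }h\ge0 .
\end{equation}

\subsection{The interaction between two sets}

In this subsection $P$ is a lattice measure with arbitrary fields, and some spins may be frozen. Write $\pm_X$ for the event that all spins of $X$ equal $\pm1$. For disjoint sets $X,Y$ of unfrozen spins, put
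\[
\theta(X,Y)=\log\frac{P(+_X,+_Y)\,P(-_X,-_Y)}{P(+_X,-_Y)\,P(-_X,+_Y)} .
\]
Part (d) below is a form of Birkhoff's contraction principle \cite{Bir57}.

\begin{lemma}\label{lembasic}
Write $\theta=\theta(X,Y)$.
\begin{enumerate}[(a)]
\item The function $\tau\mapsto\log[P(\sigma_Y=\tau\,|\,+_X)/P(\sigma_Y=\tau\,|\,-_X)]$ is increasing and has oscillation $\theta$.
\item The density of $(\sigma_X,\sigma_Y)$ with respect to the product of its marginals lies in $[e^{-2\theta},e^{2\theta}]$. Any two conditional laws of $\sigma_Y$ given $\sigma_X$ are within $\theta$ in total variation.
\item If $X\subset X'$, then $\theta(X,Y)\le\theta(X',Y)$. This remains true if the left side is computed with some spins of $X'\setminus X$ frozen.
\item If $S$ separates $X$ from $Y$, then $\theta(X,Y)\le\frac14\theta(X,S)\theta(S,Y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Marginals inherit the FKG lattice condition \cite{KR80}. Hence
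\[
\log P(\sigma_X=\tau,\sigma_Y=\tau')=p(\tau)+q(\tau')+e(\tau,\tau'),
\]
where $e$ is increasing, vanishes when either argument is identically minus, and has $e(+,+)=\theta$. This gives (a) and (b). By (a), the odds of $+_Y$ against $-_Y$ given $\sigma_{X'}$ are increasing in $\sigma_{X'}$. Under any mixture of configurations on $X'$ they lie between their two extreme values. This gives (c).

For (d), let $v$ and $v'$ be the functions of $\sigma_S$ given by (a) for $(X,S)$ and $(Y,S)$. Let $E_{\lambda,\mu}$ be the law of $\sigma_S$ given $-_X$ and $-_Y$, reweighted by $e^{\lambda v+\mu v'}$. By the Markov property,
\[
\theta(X,Y)=\int_0^1\!\!\int_0^1\Cov_{\lambda,\mu}(v,v')\,d\lambda\,d\mu\le\tfrac14\osc(v)\osc(v').\qedhere
\]
\end{proof}

\begin{lemma}\label{lemuniform}
There is a decreasing function $\vartheta:(0,\infty)\to(0,\infty)$, with $\vartheta(r)\le Ce^{-cr}$ for $r\ge1$, such that the following hold for arbitrary fields and frozen spins.
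\begin{enumerate}[(a)]
\item If $A,B$ are half-planes at distance at least $r$, then $\theta(A,B)\le\vartheta(r)$.
\item The interaction between a Euclidean square of side $4L$ and the complement of the concentric square of side $6L$ is at most $C$.
\item $\theta(\{x\},U(x,1)^c)\le C\zeta(x)$. Hence, if $d(x,X)>1$,
\begin{equation}\label{eqsite}
\theta(X,\{x\})\le C\zeta(x)\,\theta(X,U(x,1)).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Contract $X$ and $Y$ to single vertices, and treat frozen spins as fields. The number $\theta=\theta(X,Y)$ does not depend on the fields at these two vertices. Choose those fields so that the marginal of the two spins is proportional to $e^{\theta\sigma_X\sigma_Y/4}$. Theorem \ref{thmDSS} then bounds $\tanh(\theta/4)$ by the correlation of the two spins in zero field. This is the critical FK probability that $X$ is connected to $Y$ when each is wired. It only increases when the deleted frozen vertices are restored.

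The region between two half-planes at distance $r$ is conformally an $r\times\pi$ rectangle. By Theorem \ref{thmRSW} its crossing probability is bounded away from $1$. Cutting it into $\lfloor r\rfloor$ rectangles shows that the probability is at most $Ce^{-cr}$. This proves (a). Parts (b) and (c) follow from the annulus and one-arm bounds of Theorem \ref{thmRSW}, and from Lemma \ref{lembasic}(d).
\end{proof}

\subsection{Plus circuits and walls}

\begin{lemma}\label{lemcircuit}
Let $0<r\le1$ and $b\ge0$, and suppose that the field is at least $b$ on $U(z,r)$. Given any spins outside this ball, the probability that it contains no circuit of plus spins around $U(z,r/100)$ is at most $C\exp(-crb^{8/15})$.
\end{lemma}

\begin{proof}
Put $L=r/(20\rho(z))$. The Euclidean square of side $6L$ centred at $z$ lies in $U(z,r)$, and the square of side $2L$ contains $U(z,r/100)$. On the larger square the lattice field is at least $(a/\ell)^{15/8}$, where $\ell=eb^{-8/15}/\rho(z)$. By FKG we may take this constant field, and minus boundary condition on the larger square. By Lemmas \ref{lemuniform}(b) and \ref{lembasic}(b), passing to plus boundary condition changes probabilities in the square of side $4L$ by a bounded factor. Now apply Theorem \ref{thmCJN}(a) in units of $\ell$, noting that $L/\ell=rb^{8/15}/(20e)$.
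\end{proof}

We next replace frozen half-planes by compactly supported fields. Let $0<\epsilon\le1$, and let $(A,B)$ be a pair at distance $R\ge10\epsilon$. Let $A_r\supset A$ be obtained by moving $A$ a distance $r$ towards $B$ along the common perpendicular. Let $T_A\subset A_{2\epsilon}$ be the $2\epsilon$-neighbourhood of the segment of $\partial A$ of length $2L+2$ centred at the foot of that perpendicular. Define $B_r$ and $T_B$ symmetrically.

Suppose that the field $u$ satisfies $|u|\le K$ on $T_A\cup T_B$. For $b\ge0$ and $L\ge1$ put
\[
f=(b+K)1_{T_A},\qquad g=(b+K)1_{T_B},\qquad Z(k)=Ee^{\phi^a(k)},
\]
and
\[
\kappa(A,B)=\log\frac{P(+_A,+_B)}{P(+_A)P(+_B)},\qquad
\eta=C_\epsilon\bigl(Le^{-c\epsilon b^{8/15}}+e^{-cL}\bigr).
\]

\begin{lemma}\label{lemwall}
For a suitable constant $C_\epsilon$,
\begin{align}
\theta(A,B)&\le\log\frac{Z(f+g)Z(-f-g)}{Z(f-g)Z(g-f)}+\eta\,\theta(A_{4\epsilon},B_{4\epsilon}),\label{eqwall1}\\
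\kappa(A,B)&\le\log\frac{Z(f+g)}{Z(f)Z(g)}+\eta\,\theta(A_{4\epsilon},B_{4\epsilon}).\label{eqwall2}
\end{align}
\end{lemma}

\begin{proof}
We allow $C_\epsilon$ to grow from line to line.

\emph{(1) One wall.} Let $F$ be an increasing function of the spins outside $A_{3\epsilon}$. We claim that
\begin{equation}\label{eqonewall}
E_{u+f}F\ge E_u[F\,|\,+_A]-\eta\osc(F),
\end{equation}
whatever the fields and frozen spins in $B_{4\epsilon}$. We may assume that $0\le F\le1$, and that $L$ is large in terms of $\epsilon$.

Let $J$ be the union of the two half-planes beyond the segment of $\partial A$ of length $2L$ centred at the foot. The complement of $A_{3\epsilon}$ projects onto an interval of $\partial A$ of length at most $C_\epsilon$. So it is at distance at least $L-C_\epsilon$ from $J$.

Let $\Gamma$ be the curve outside $A$ at distance $\epsilon$ from it. Cover $\Gamma\setminus J$ by at most $CL/\epsilon$ balls $U(z_i,\epsilon/400)$ centred on it. Each $U(z_i,\epsilon/2)$ lies in $T_A\setminus A$. By Lemma \ref{lemcircuit}, with probability at least $1-\eta$ in the field $u+f$, each of these balls contains a plus circuit around $U(z_i,\epsilon/200)$. Then no minus path that starts next to $A\setminus J$ and avoids $J$ can cross $\Gamma$.

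Reveal the spins in $A\cup J$, the minus clusters of the complement of $A\cup J$ that are adjacent to $A\setminus J$, and the neighbours of these clusters and of $A\setminus J$. The revealed neighbours outside $A\cup J$ are plus. Suppose that no revealed cluster crosses $\Gamma$. Then, by the Markov property and FKG, the conditional mean of $F$ is at least $E_u[F\,|\,+_{A\setminus J},-_J]$. Now switch the two parts of $J$ to plus, one at a time. By Lemmas \ref{lembasic}(b) and \ref{lemuniform}(a), this changes the mean by at most $2\vartheta(L-C_\epsilon)$. The result is at least $E_u[F\,|\,+_A]$, which proves \eqref{eqonewall}.

\emph{(2) Ratios.} Let $(Y^+,Y^-)$ be one of
\[
(1_{+_B},1_{-_B}),\qquad (e^{\phi^a(g)},e^{-\phi^a(g)}),\qquad(1_{+_B},1),\qquad(e^{\phi^a(g)},1).
\]
For a nonnegative function $X$ of the spins in $A_{4\epsilon}$, put $\mathcal R(X)=\log(E[XY^+]/E[XY^-])$. Then $e^{\mathcal R(X)}$ is the mean, under the measure reweighted by $XY^-$, of
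\[
F=\frac{E[Y^+\,|\,\sigma_{A_{4\epsilon}}]}{E[Y^-\,|\,\sigma_{A_{4\epsilon}}]}.
\]
This function depends only on the spins along $\partial A_{4\epsilon}$. It is increasing, by FKG and Lemma \ref{lembasic}(a). The same lemma gives $\max F/\min F\le e^{\theta'}$, where $\theta'=\theta(A_{4\epsilon},B_{4\epsilon})\le\vartheta(2\epsilon)$. So \eqref{eqonewall} gives
\[
\mathcal R(1_{+_A})\le\mathcal R(e^{\phi^a(f)})+\eta\theta' .
\]
(If $\eta$ is not small, use that any two values of $\mathcal R$ differ by at most $\theta'$.) Likewise $e^{-\mathcal R(X)}$ is the mean of the decreasing function $1/F$ under the measure reweighted by $XY^+$. The spin-flipped form of \eqref{eqonewall} gives
\[
\mathcal R(1_{-_A})\ge\mathcal R(e^{-\phi^a(f)})-\eta\theta' .
\]
We have $\theta(A,B)=\mathcal R(1_{+_A})-\mathcal R(1_{-_A})$ for the first choice of $(Y^+,Y^-)$, and $\kappa(A,B)=\mathcal R(1_{+_A})-\mathcal R(1)$ for the third. Make the above replacements on the side of $A$, and then exchange the roles of $A$ and $B$. This proves the lemma.
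\end{proof}

\section{The exponent $\Delta$ controls the interaction}

Fix $h$, and let $\theta^a_N$ be the interaction in the field $h1_{U_N}$. Define
\[
\Theta(R)=\lim_{D\to\infty}\ \sup\ \limsup_{a\downarrow0}\theta^a_N(A,B).
\]
The supremum is over all $N$ and all pairs determined by a segment of length $R$ contained in $U_{N-D}$. By Lemma \ref{lembasic}(c) and (d),
\begin{equation}\label{eqsubmult}
\Theta(R+R')\le\tfrac14\Theta(R)\Theta(R').
\end{equation}

\begin{proposition}\label{propTheta}
Write $\Delta=\Delta(h)$.
\begin{enumerate}[(a)]
\item $\Theta(R)\ge4e^{-\Delta R}$ for $R>0$.
\item $\Theta(R)\le Ce^{-\min(\Delta,2)R}$ for $R\ge1$.
\item If $|h|\le K$ and $1\le\Delta\le2$, then $G_h(r)\ge c_Ke^{-\Delta r}$ for $r\ge2$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Two applications of \eqref{eqsite} give
\begin{equation}\label{eqcov}
\Cov(\sigma_x,\sigma_y)\le C\zeta(x)\zeta(y)\,\theta(U(x,1),U(y,1))\qquad\text{if }d(x,y)>2 .
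\end{equation}
Summing over $x$ and $y$ yields $G_h(R+4)\le C\Theta(R)$. By \eqref{eqsubmult}, $G_h(nR+4)\le C(\Theta(R)/4)^n$. Now let $n\to\infty$.

(b) For $1\le R\le10$ use Lemma \ref{lemuniform}(a). For $R\ge10$ apply \eqref{eqwall1} with $\epsilon=1$ and let $a\downarrow0$. Move the pair by an isometry to a fixed position centred at $0$. The field becomes $h1_\Omega$ with $\Omega\supset U_D$. Letting $D\to\infty$ gives
\begin{equation}\label{eqTX}
\Theta(R)\le X(R)+\eta\,\Theta(R-8),
\end{equation}
where $X(R)$ is the logarithm in \eqref{eqwall1}, computed under $P_h^+$.

Use the Hilbert space of the half-plane $A_3$, and put
\[
w^\pm=\frac{e^{\pm\phi(f)}}{Z(\pm f)}-1,\qquad t=R-6 .
\]
For signs $\alpha,\beta$ we have
\[
\frac{Z(\alpha f+\beta g)}{Z(\alpha f)Z(\beta g)}=1+\langle w^\alpha,e^{-t\HH}w^\beta\rangle .
\]
The support of $f$ and its mirror image lie in half-planes at distance $2$. By Lemmas \ref{lembasic}(b) and \ref{lemuniform}(a), the displayed ratio lies in $[e^{-2\vartheta(2)},e^{2\vartheta(2)}]$ for all $t\ge0$. In particular $\|w^\pm\|\le C$, however strong the field $f$ is. The vectors $w^\pm$ are orthogonal to the constants. With $w=w^+-w^-$ we obtain
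\begin{equation}\label{eqX}
X(R)=\langle w,e^{-t\HH}w\rangle+O(e^{-2\Delta t})\le Ce^{-\Delta t}.
\end{equation}
Let $b\to\infty$ and then $L\to\infty$ in \eqref{eqTX}. Then $\eta\to0$, which proves (b).

(c) By (b), we can fix universal $b$ and $L$ so that the last term of \eqref{eqTX} is at most $2e^{-\Delta R}$. By (a), $X(R)\ge2e^{-\Delta R}$. Let $R\to\infty$ in \eqref{eqX}. We find that the projection of $w$ onto the eigenspace of $\HH$ with eigenvalue $\Delta$ has norm at least $c$.

The exponential moments of $\phi(f)$ are bounded in terms of $K$. So we can truncate $w$ to a function $w'$ of $\phi(f)$, with Lipschitz constant at most $C_K$, whose projection has norm at least $c/2$. Newman's inequality then gives, for large $t$,
\[
\tfrac14c^2e^{-\Delta t}\le\Cov(\mathsf rw',\tau_tw')\le C_K^2\Cov(\mathsf r\phi(f),\tau_t\phi(f))\le C_K'G_h(t-C).
\]
Since $G_h$ is nonincreasing, (c) follows.
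\end{proof}

\begin{proposition}\label{propone}
We have $M'(h)\ge\chi(h)$ wherever $M$ is differentiable, and $\Delta(h)\ge1$ for all $h$.
\end{proposition}

\begin{proof}
Let $k$ be a test function with $0\le k\le1$, and let $s>0$. By FKG, $P^+_{h+s}$ dominates $P_h^+$ reweighted by $e^{s\phi(k)}$. Hence $M'(h)\vol(U_1)\ge\Cov^+_h(\phi(1_{U_1}),\phi(k))$. Take $k=\vol(U_1)^{-1}\int_{U_n}1_{U(w,1)}\,d\vol(w)$ and let $n\to\infty$. This gives $M'\ge\chi$.

Since $M$ is monotone, $\chi(h)<\infty$ for almost every $h$. Circles of radius $r$ have length $2\pi\sinh r$, so $\Delta(h)\ge1$ for these $h$. By \eqref{eqGupper}, $G_h(r)\le Ce^{-r}$ for these $h$, with a universal $C$.

For $h<0$, the $P_h^+$-mean of an increasing bounded continuous function is the infimum over $N$ of continuous nondecreasing functions of $h$. So $P_h^+$ is right-continuous on $(-\infty,0)$, and the bound $G_h(r)\le Ce^{-r}$ extends to all $h<0$. For $h\ge0$ use \eqref{eqpositive}.
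\end{proof}

\section{Stability of the plus state and the spinodal}

\subsection{Stability when $\Delta>1$}

Suppose that $\Delta(h_0)>1$, and put
\[
\delta=\min(\Delta(h_0)-1,1),\qquad\gamma=1+\delta/2 .
\]
Given $N>D$, let $\Lambda(z)=1$ on $U_{N-D}$ and $\Lambda(z)=e^{2D}$ elsewhere.

\begin{proposition}\label{propstab}
There are a universal $c_0>0$ and a number $D=D(h_0)$ with the following property. Let $N>D$, and let $a$ be small enough in terms of $N$ and $h_0$. Let $v$ be supported in $U_N$ and satisfy $|v|\Lambda\le c_0\delta^2$. Then, in the field $h_01_{U_N}+v$,
\begin{equation}\label{eqstab}
\Cov(\sigma_x,\sigma_y)\le C\zeta(x)\zeta(y)\Lambda(y)e^{-\gamma d(x,y)}
\end{equation}
for all $x\in U_{N-D}$ and $y\in U_N$ with $d(x,y)\ge5$.
\end{proposition}

\begin{proof}
Call a segment \emph{interior} if it lies in $U_{N-D}$. Write $\theta[I]$ for the interaction of the pair determined by a segment $I$, and $|I|$ for its length.

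\emph{(1) The starting point.} Let $C_1$ be a large universal constant, and put
\[
R=\frac2\delta\log\frac{C_1}2\ge10 .
\]
We can choose $D$ so that, for $v=0$ and small $a$,
\begin{equation}\label{eqstart}
\theta[I]\le C_1e^{-(1+\delta)|I|}\qquad\text{for all interior $I$ with }10\le|I|\le R .
\end{equation}
To see this, shorten $I$ at both ends, by at least $1/2$, to a segment of length $\lfloor|I|\rfloor-1$. The pair of the shorter segment contains the pair of $I$, and also the pairs of all nearby segments. By compactness and Lemma \ref{lembasic}(c), finitely many shorter segments suffice for each $N$. Their lengths are integers at most $R$. Apply Proposition \ref{propTheta}(b) to these lengths.

Call a field \emph{admissible} if \eqref{eqstart} holds with $2C_1$ in place of $C_1$. We will show that all fields in the statement are admissible.

\emph{(2) Decay in an admissible field.} By the choice of $R$, interior segments of length $R$ have $\theta[I]\le4e^{-\gamma R}$. Cut a longer segment into pieces of length $R$ and a remainder. Use Lemma \ref{lembasic}(d), and Lemma \ref{lemuniform}(a) if the remainder is short. This gives
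\begin{equation}\label{eqdecay}
\theta[I]\le Ce^{-\gamma|I|}\qquad\text{for all interior $I$ with }|I|\ge1 .
\end{equation}

Next let $p\in U_{N-D}$, $z\in U_N$, $t=d(p,z)$ and $2\le r\le t-2$. Let $J_r$ be the half-plane that contains $z$ and is bounded by the perpendicular to $[p,z]$ at distance $r$ from $p$. We claim that
\begin{equation}\label{eqleg}
\theta(J_r^c,\{z\})\le C\zeta(z)\Lambda(z)e^{-\gamma(t-r)} .
\end{equation}
If $z\in U_{N-D}$, the segment $[p,z]$ is interior, and the claim follows from \eqref{eqsite} and \eqref{eqdecay}. In general, every $w\in[p,z]$ is within distance $1$ of $[0,p]\cup[0,z]$, so
\[
d(0,w)\le\max\bigl(d(0,p)-d(p,w),\,d(0,z)-d(z,w)\bigr)+2 .
\]
Hence the part of $[p,z]$ at distance between $r$ and $t-D-2$ from $p$ is interior. Apply \eqref{eqdecay} to it, or Lemma \ref{lemuniform}(a) if its length is less than $1$. Since $\gamma\le2$, the loss is at most $Ce^{2D}$. This proves \eqref{eqleg}. The same argument, with \eqref{eqsite} applied at both ends, shows that \eqref{eqstab} holds in every admissible field.

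\emph{(3) The derivative.} Let $(A,B)$ be the pair of an interior segment $I$ of length $\ell\in[10,R]$. Let $m_z^{\alpha\beta}$ be the mean of $\sigma_z$ given $\alpha_A$ and $\beta_B$. The derivative of $\theta(A,B)$ in the direction $v$ is
\[
\sum_{z\notin A\cup B}\zeta(z)^{15}v(z)W(z),\qquad W(z)=m_z^{++}-m_z^{+-}-m_z^{-+}+m_z^{--}.
\]
We bound $W$ in an admissible field.

Let $p\in I$ be the projection of $z$ onto the geodesic through $I$. Put $s=d(p,A)\in(0,\ell)$ and $t=d(p,z)$. On each side of $I$ the area element is $\cosh t\,dt\,ds$. By symmetry we may assume that $s\le\ell/2$. Let $S_q^-$ and $S_q^+$ be the half-planes on which the coordinate $s$ is at most $q$ and at least $q$, respectively. Thus $A=S_0^-$ and $B=S^+_\ell$.

The half-plane $J_r$ projects onto the interval of half-length $q$ about $p$, where $\sinh q\sinh r=1$. We take
\[
r=2+\log\frac1{\min(s,1)} .
\]
Then $J_r$ is disjoint from $A$, $S^-_{s-1}$ and $S^+_{s+1}$.

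Suppose first that $s\ge3$. Let $v_A$ be the function of Lemma \ref{lembasic}(a) for $(A,S^+_{s-1})$, and let $v_B$ be the one for $(B,S^-_{s+1})$. They depend only on the spins along $\partial S^-_{s-1}$ and $\partial S^+_{s+1}$, respectively. Let $m$ be the conditional mean of $\sigma_z$ given the spins in $S^-_{s-1}\cup S^+_{s+1}$. As in the proof of Lemma \ref{lembasic}(d), $W(z)$ is an integral over $(\lambda,\mu)\in[0,1]^2$ of the third cumulant of $v_A$, $v_B$ and $m$. So
\[
|W(z)|\le\osc(v_A)\osc(v_B)\osc(m).
\]
The first two factors are bounded by \eqref{eqdecay}. The third is bounded by \eqref{eqleg} if $t\ge4$, and by Lemma \ref{lemuniform}(c) otherwise. Therefore
\begin{equation}\label{eqW1}
|W(z)|\le C\zeta(z)\Lambda(z)e^{-\gamma\ell}e^{-\gamma t}\qquad(s\ge3).
\end{equation}

Now suppose that $s<3$. Freeze $A$ to a sign $\alpha$ and change only $B$. Lemma \ref{lembasic}(b)--(d) give
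\[
|m_z^{\alpha+}-m_z^{\alpha-}|\le C\,\theta(S_5^-,B)\,\theta(S_5^+,\{z\}\,|\,\alpha_A).
\]
The first interaction is at most $Ce^{-\gamma\ell}$. We bound the second in two ways. Since $d(z,S_5^+)\ge\max(2,t)$, Lemma \ref{lemuniform} bounds it by $C\zeta(z)e^{-ct}$. If $t\ge r+2$, it is also at most $\theta(J_r^c,\{z\})$, because $A\cup S_5^+\subset J_r^c$; then \eqref{eqleg} applies. If $t<r+2$, then $se^t\le C$. Therefore
\begin{equation}\label{eqW2}
|W(z)|\le C\zeta(z)\Lambda(z)e^{-\gamma\ell}\min\bigl(e^{-ct},(se^t)^{-\gamma}\bigr)\qquad(s<3).
\end{equation}

We now integrate these bounds. The region $s\ge3$ contributes
\[
\int_3^{\ell/2}\!\!\int_0^\infty e^{-\gamma t}\cosh t\,dt\,ds\le\frac{C\ell}\delta\le\frac C{\delta^2}.
\]
For the region $s<3$, the substitution $x=se^t$ gives at most
\[
\int_0^\infty\!\!\int_0^\infty\min(e^{-ct},x^{-\gamma})\,dx\,dt=\frac{\gamma^2}{c(\gamma-1)^2}\le\frac C{\delta^2}.
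\]
For fixed $N$ and small $a$, the lattice sums over $U_N$ are at most twice these bounds, uniformly in $I$. Recall that $|v|\Lambda\le c_0\delta^2$ and $e^{\delta\ell/2}\le C_1/2$. It follows that, in an admissible field, the derivative of $\theta[I]$ in the direction $v$ has absolute value at most
\begin{equation}\label{eqderiv}
C_2c_0\,e^{-(1+\delta)|I|},
\end{equation}
with a universal $C_2$.

\emph{(4) Continuity.} Choose $c_0=C_1/(2C_2)$, and consider the fields $h_01_{U_N}+\lambda v$ for $0\le\lambda\le1$. As long as they remain admissible, \eqref{eqstart} and \eqref{eqderiv} give $\theta[I]\le\frac32C_1e^{-(1+\delta)|I|}$. There are only finitely many lattice pairs, and their interactions are continuous in $\lambda$. So admissibility holds up to $\lambda=1$, and step (2) gives \eqref{eqstab}.
\end{proof}

\begin{corollary}\label{corstab}
Suppose that $\Delta(h_0)>1$.
\begin{enumerate}[(a)]
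\item If $h_0\le0$ and $h_0-c_0\delta^2\le h\le h_0$, then $\Delta(h)>1$ and $M(h_0)-M(h)\le C(h_0-h)/\delta$.
\item If $|h-h_0|\le c_0\delta^2e^{-2D}$, then $|M(h)-M(h_0)|\le Ce^{2D}|h-h_0|/\delta$ and
\[
M(h)\vol(U_1)=\lim_{n\to\infty}\frac{E^+_{h_0}\bigl[\phi(1_{U_1})\,e^{(h-h_0)\phi(1_{U_n})}\bigr]}{E^+_{h_0}\bigl[e^{(h-h_0)\phi(1_{U_n})}\bigr]} .
\]
\end{enumerate}
\end{corollary}

\begin{proof}
Suppose that $v$ is changed by at most $q$ on a set $V$, within the range allowed by Proposition \ref{propstab}. By \eqref{eqstab}, and the variance bound near the diagonal, the mean of $\phi(1_{U_1})$ changes by at most
\begin{equation}\label{eqresponse}
Cq\int_V\Lambda(y)e^{-\gamma d(0,y)}\,d\vol(y)
\end{equation}
in the limit $a\downarrow0$. Here $\int_{\DD}e^{-\gamma d(0,y)}\,d\vol(y)\le C/\delta$.

For (a), take $v=(h-h_0)1_{U_n}$ with $n\le N-D$. The total field lies between $h1_{U_N}$ and $h1_{U_n}$. So the measure converges to $P_h^+$ when $a\downarrow0$, $N\to\infty$ and $n\to\infty$, in this order. Then \eqref{eqstab} gives $\Delta(h)\ge\gamma$, and \eqref{eqresponse} gives the bound on $M$.

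For (b), compare $v=(h-h_0)1_{U_N}$ with $v=0$ and with $v=(h-h_0)1_{U_n}$. In the second comparison \eqref{eqresponse} tends to zero as $n\to\infty$, uniformly in $N$.
\end{proof}

\subsection{Proofs of Theorems \ref{thmphase} and \ref{thmmain}}

\begin{proof}[Proof of Theorem \ref{thmphase}]
Let $\mathcal U=\{h>0:P_h^+=P_h^-\}$. By symmetry, and since $M(0)>0$, the first assertion says that $\mathcal U=(h_c,\infty)$ with $0<h_c<\infty$.

\emph{(1) $\mathcal U$ contains all large $h$.} Take the lattice measure with minus boundary condition and field $h1_{U_N}$. Fix a maximal $1/200$-separated subset of $\DD$. Call a point $z$ of it \emph{bad} if $U(z,1)$ contains no plus circuit around $U(z,1/100)$.

A minus path from $U_n$ to the complement of $U_{N-2}$ produces a self-avoiding sequence of $k\ge c(N-n)$ bad points in $U_{N-1}$, for large $N$. The sequence starts next to $U_n$ and has steps of length at most $1/50$. There are at most $C_nC^k$ such sequences. In each, at least $ck$ points have disjoint unit balls. By Lemma \ref{lemcircuit}, for large $h$ the probability of such a path tends to zero when $a\downarrow0$ and then $N\to\infty$.

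Reveal the spins outside $U_{N-2}$ and the minus clusters adjacent to them. If there is no such path, the conditional law near $U_{n-1}$ has a plus boundary condition. It therefore dominates the plus measure with the same field. Hence $P_h^-$ dominates $P_h^+$, and the two are equal.

\emph{(2) If $h_1\in\mathcal U$ and $h>h_1$, then $h\in\mathcal U$.} The state $P_h^-$ dominates $P_{h_1}^-=P_{h_1}^+$ reweighted by $e^{(h-h_1)\phi(1_{U_n})}$. This in turn dominates $Q_{h1_{U_n}}$. Let $n\to\infty$.

\emph{(3) $\mathcal U$ is open.} Let $h_0\in\mathcal U$. Then $P^+_{-h_0}$ is the image of $P^+_{h_0}$ under $\phi\mapsto-\phi$. So $\Delta(-h_0)=\Delta(h_0)\ge2$, by \eqref{eqpositive}. Apply Corollary \ref{corstab}(b) at $h_0$ and at $-h_0$. It gives $M(h)=-M(-h)$ for all $h$ near $h_0$.

\emph{(4) $\mathcal U$ contains no small $h$.} By Corollary \ref{corstab}(a) at $h_0=0$, we have $M(-h)>0>-M(h)$ for small $h>0$.

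Thus $\mathcal U=(h_c,\infty)$. Finally, for $h<-h_c$,
\[
M(h)=-M(-h)\le-M(h_c)<M(-h_c),
\]
where the last inequality holds because $h_c\notin\mathcal U$. So $M$ jumps at $-h_c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmmain}]
We have $\Delta\ge1$ by Proposition \ref{propone}, and $\Delta(0)=2$ by \eqref{eqpositive}. By Corollary \ref{corstab}(b), $M$ is continuous wherever $\Delta>1$. Since $M$ jumps at $-h_c$, it follows that $\Delta(-h_c)=1$.

Let $-h_c\le h\le0$ with $\Delta(h)>1$. By Corollary \ref{corstab}(a), the interval $[h-c_0\delta^2,h]$ does not contain $-h_c$, where $\delta=\min(\Delta(h)-1,1)$. Hence $c_0\delta^2<h+h_c$. This is the first bound in \eqref{eqmain1}, and it shows that $\Delta(h)\le2$ for $h$ near $-h_c$.

The second bound in \eqref{eqmain1} now follows from \eqref{eqGupper} and Proposition \ref{propTheta}(c). Integrating it gives $\chi(h)\ge c/(\Delta(h)-1)$, and hence the first bound in \eqref{eqmain2}. The second follows from $M(h)-M(-h_c)\ge\int_{-h_c}^hM'$ and Proposition \ref{propone}.
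\end{proof}

\section{The flat-space limit}

Let $\Phi^k$ be the flat full-plane field with magnetic field $k>0$. Consider the indicators of two equal Euclidean discs centred on the real axis, separated by a gap $w$. By reflection positivity, their covariance under $\Phi^k$ is a Laplace transform in $w$. Its decay rate is $m_*k^{8/15}$, by Theorem \ref{thmCJN}(b) and the covering argument of Section \ref{secstates}. In particular the covariance is at most the variance times $\exp(-m_*k^{8/15}w)$.

For $h>0$ put $m=h^{8/15}$. Let $G^r_h$ be defined like $G_h$, with balls of radius $r$. It is a Laplace transform on $[2r,\infty)$ with decay rate at least $\Delta(h)$.

The lower bound in Theorem \ref{thmflat} rests on the following lemma. It controls minus walls by plus walls, to which GHS applies.

\begin{lemma}\label{lemplus}
For a pair $(A,B)$ at distance at least $3\epsilon$, and in any field, $\theta(A,B)\le C_\epsilon\,\kappa(A_\epsilon,B_\epsilon)$.
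\end{lemma}

\begin{proof}
Let $V$ be an increasing function, with mean zero, of the spins outside $A_\epsilon$. Then $\bar V=E[V\,|\,\sigma_{A_\epsilon}]$ is increasing and has mean zero, so $E|\bar V|\le2E[V\,|\,+_{A_\epsilon}]$. It depends only on the spins along $\partial A_\epsilon$. By Lemmas \ref{lembasic}(b) and \ref{lemuniform}(a),
\begin{equation}\label{eqplus}
E[V\,|\,+_A]-E[V\,|\,-_A]\le C_\epsilon E[V\,|\,+_{A_\epsilon}].
\end{equation}
Take $V=1_{+_B}/P(+_B)-1_{-_B}/P(-_B)$, and write $p_{\alpha\beta}=P(\alpha_A,\beta_B)/(P(\alpha_A)P(\beta_B))$. The left side of \eqref{eqplus} is $p_{++}+p_{--}-p_{+-}-p_{-+}$. We have $p_{++},p_{--}\ge1\ge p_{+-},p_{-+}\ge c_\epsilon$, so this is at least $c_\epsilon\theta(A,B)$.

On the right side, $E[V\,|\,+_{A_\epsilon}]=E[V'\,|\,+_B]-E[V'\,|\,-_B]$, where $V'=1_{+_{A_\epsilon}}/P(+_{A_\epsilon})-1$. By \eqref{eqplus} with $A$ and $B$ exchanged, this is at most $C_\epsilon(e^{\kappa(A_\epsilon,B_\epsilon)}-1)$. Finally $0\le\kappa(A_\epsilon,B_\epsilon)\le2\vartheta(\epsilon)$.
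\end{proof}

\begin{proof}[Proof of Theorem \ref{thmflat}]
\emph{(1) Lower bound.} Fix $0<t<1$ and $0<\epsilon<t/100$. Constants may depend on $t$ and $\epsilon$, but not on $h$.

Since $\rho\ge2$, the field $h\rho^{15/8}$ dominates the flat field $k=2^{15/8}h$ in $\DD$. The plus boundary condition is an infinite field outside $\DD$. By GHS, covariances under $P_h^+$ are at most those of $\Phi^k$. (On $\DD\setminus U_N$ the field is absent, but the flat magnetization of this collar tends to zero, with its exponential moments, as $N\to\infty$.) Two balls of radius $\epsilon$ at distance $r\le t$, placed symmetrically about $0$, have Euclidean gap $2\tanh((r-2\epsilon)/4)$. Therefore
\begin{equation}\label{eqflatG}
G_h^\epsilon(r)\le C\exp\bigl(-m_*m(r-2\epsilon)(1-t^2)\bigr),\qquad 2\epsilon\le r\le t .
\end{equation}

Let $(A,B)$ be a pair at distance $t$. Apply Lemma \ref{lemplus}, and then \eqref{eqwall2} to $(A_\epsilon,B_\epsilon)$. Take $K=h$, $L=C_3m$ and $b=C_3h$, with $C_3$ so large that $\eta\le Ce^{-m_*m}$. By GHS,
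\[
\log\frac{Z(f+g)}{Z(f)Z(g)}\le\Cov(\phi^a(f),\phi^a(g)).
\]
Each tube is covered by $Cm$ balls of radius $\epsilon$ centred in it, and the two tubes are at distance at least $t-6\epsilon$. Passing to the limit as in \eqref{eqTX}, we obtain
\[
\Theta(t)\le Ch^2m^2G_h^\epsilon(t-6\epsilon)+Ce^{-m_*m}.
\]
Proposition \ref{propTheta}(a) and \eqref{eqflatG} now give
\[
\liminf_{h\to\infty}\Delta(h)/m\ge m_*(1-8\epsilon/t)(1-t^2).
\]
Let $\epsilon\downarrow0$ and then $t\downarrow0$.

\emph{(2) Upper bound.} For $u>2$, the Laplace representation and the variance bound give
\[
m^{15/4}G_h^{1/m}(u/m)\le Ce^{-\Delta(h)(u-2)/m}.
\]
Place the two balls symmetrically about $0$, and fix $q\in(0,1)$. By GHS their covariance decreases if we impose plus spins on $\{|z|\ge q\}$ and raise the field inside to its maximum. Dilate by $2m$. The result is the flat model with constant field $k=(1-q^2)^{-15/8}$, in a disc of radius $2mq$ with plus boundary condition. The two balls converge to unit discs at distance $u$.

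As $m\to\infty$ this model converges locally to $\Phi^k$. Indeed, it dominates the full-plane model. Conversely, by Theorem \ref{thmCJN}(a), the full-plane model contains with probability tending to one a plus circuit in the disc that surrounds any given compact set.

Let $C_k(u)$ be the covariance of the two unit discs under $\Phi^k$. We have shown that $\liminf_{h\to\infty}m^{15/4}G_h^{1/m}(u/m)\ge C_k(u)$. Hence
\[
\limsup_{h\to\infty}\frac{\Delta(h)}m\le\frac{\log(C/C_k(u))}{u-2}.
\]
The right side tends to $m_*k^{8/15}$ as $u\to\infty$. Finally let $q\downarrow0$.
\end{proof}

\section*{Appendix: Some key ingredients}
\renewcommand*{\thetheorem}{\Alph{theorem}}
\setcounter{theorem}{0}

\begin{theorem}[{\cite[Theorems 1.3 and 1.8]{CGN15}}]\label{thmCGN}
Consider the critical Ising model with plus boundary condition in a bounded, smooth, simply connected domain. The field $a^{15/8}\sum_x\sigma_x\delta_x$ converges in law, as a random distribution, when $a\downarrow0$. The limit is conformally covariant with scaling dimension $1/8$.
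\end{theorem}

\begin{theorem}[\cite{CHI}]\label{thmCHI}
In $\DD$ with plus boundary condition and no field, $\zeta(x)^{-1}\langle\sigma_x\rangle$ converges locally uniformly to a positive constant. Away from the diagonal,
\[
\frac{\langle\sigma_x\sigma_y\rangle}{\langle\sigma_x\rangle\langle\sigma_y\rangle}\longrightarrow\Bigl(\frac{s+s^{-1}}2\Bigr)^{1/2},\qquad s=\bigl(\tanh\tfrac12d(x,y)\bigr)^{1/2}.
\]
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.1 and Corollary 1.3]{DSS}}]\label{thmDSS}
Consider a ferromagnetic Ising model on a finite graph. Let the fields $g$ and $k$ take values in $[-\infty,\infty]$ and $[0,\infty]$, with $\min(|g_x|,k_x)<\infty$ for all $x$. Then
\[
\langle\sigma_o\rangle_{g+k}-\langle\sigma_o\rangle_{g-k}\le\langle\sigma_o\rangle_k-\langle\sigma_o\rangle_{-k},
\qquad \Cov_g(\sigma_x,\sigma_y)\le\langle\sigma_x\sigma_y\rangle_0 .
\]
\end{theorem}

\begin{theorem}[\cite{DHN,CDH}]\label{thmRSW}
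The following hold for the critical FK--Ising model on $a\mathbb Z^2$, uniformly in the boundary condition. A topological rectangle whose extremal length is at least $\ell>0$ is crossed with probability at most $1-c(\ell)$. A square annulus with ratio of sides $3/2$ is crossed with probability at most $1-c$. A given vertex is connected to Euclidean distance $r$ with probability at most $C(a/r)^{1/8}$. Consequently $\langle\sigma_x\sigma_y\rangle_0\le Ca^{1/4}|x-y|^{-1/4}$.
\end{theorem}

\begin{theorem}[{\cite[Proposition 2 and Corollary 2]{CJN}}]\label{thmCJN}
\leavevmode
\begin{enumerate}[(a)]
\item Let the lattice field be $a^{15/8}$. There are $a_0,L_0,c>0$ such that the following holds for $a\le a_0$, $L\ge L_0$ and every FK boundary condition. With probability at least $1-e^{-cL}$, the annulus $[-2L,2L]^2\setminus[-L,L]^2$ contains a surrounding circuit of vertices connected to the ghost. In the Edwards--Sokal coupling these vertices have spin plus.
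\item The mass of $\Phi^k$ is $m_*k^{8/15}$, with $0<m_*<\infty$. Here the mass is the supremum of the exponential rates at which $\Cov(\Phi^k(f),\Phi^k(g))$ decays, for all $f,g\in C_0^\infty(\mathbb R^2)$, when $g$ is translated along an axis.
\end{enumerate}
\end{theorem}

\begin{thebibliography}{99}

\bibitem{AN84} M. Aizenman and C. M. Newman, Tree graph inequalities and critical behavior in percolation models, \emph{J. Stat. Phys.} 36 (1984).

\bibitem{Bir57} G. Birkhoff, Extensions of Jentzsch's theorem, \emph{Trans. Amer. Math. Soc.} 85 (1957).

\bibitem{CW90} C. G. Callan and F. Wilczek, Infrared behavior at negative curvature, \emph{Nucl. Phys. B} 340 (1990).

\bibitem{CGN15} F. Camia, C. Garban and C. M. Newman, Planar Ising magnetization field I. Uniqueness of the critical scaling limit, \emph{Ann. Probab.} 43 (2015).

\bibitem{CGN16} F. Camia, C. Garban and C. M. Newman, Planar Ising magnetization field II. Properties of the critical and near-critical scaling limits, \emph{Ann. Inst. H. Poincar\'e Probab. Stat.} 52 (2016).

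\bibitem{CJN} F. Camia, J. Jiang and C. M. Newman, Exponential decay for the near-critical scaling limit of the planar Ising model, \emph{Comm. Pure Appl. Math.} 73 (2020); arXiv:1707.02668.

\bibitem{CDH} D. Chelkak, H. Duminil-Copin and C. Hongler, Crossing probabilities in topological rectangles for the critical planar FK-Ising model, \emph{Electron. J. Probab.} 21 (2016).

\bibitem{CHI} D. Chelkak, C. Hongler and K. Izyurov, Conformal invariance of spin correlations in the planar Ising model, \emph{Ann. of Math.} 181 (2015).

\bibitem{CDJK} C. Copetti, L. Di Pietro, Z. Ji and S. Komatsu, Taming mass gap with anti-de-Sitter space, arXiv:2312.09277.

\bibitem{DSS} J. Ding, J. Song and R. Sun, A new correlation inequality for Ising models with external fields, \emph{Probab. Theory Related Fields} 186 (2023); arXiv:2107.09243.

\bibitem{DF04} B. Doyon and P. Fonseca, Ising field theory on a pseudosphere, arXiv:hep-th/0404136.

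\bibitem{DHN} H. Duminil-Copin, C. Hongler and P. Nolin, Connection probabilities and RSW-type bounds for the two-dimensional FK Ising model, \emph{Comm. Pure Appl. Math.} 64 (2011).

\bibitem{Geo} H.-O. Georgii, \emph{Gibbs Measures and Phase Transitions}, 2nd ed., de Gruyter, 2011.

\bibitem{GRZ} V. Gorbenko, S. Rychkov and B. Zan, Walking, weak first-order transitions, and complex CFTs, \emph{JHEP} 10 (2018) 108.

\bibitem{GHS} R. B. Griffiths, C. A. Hurst and S. Sherman, Concavity of magnetization of an Ising ferromagnet in a positive external field, \emph{J. Math. Phys.} 11 (1970).

\bibitem{HMPV} M. Hogervorst, M. Meineri, J. Penedones and K. S. Vaziri, Hamiltonian truncation in anti-de Sitter spacetime, \emph{JHEP} 08 (2021) 063.

\bibitem{Isa84} S. N. Isakov, Nonanalytic features of the first order phase transition in the Ising model, \emph{Comm. Math. Phys.} 95 (1984).

\bibitem{JS99} J. Jonasson and J. E. Steif, Amenability and phase transition in the Ising model, \emph{J. Theoret. Probab.} 12 (1999).

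\bibitem{KLSS} D. B. Kaplan, J.-W. Lee, D. T. Son and M. A. Stephanov, Conformality lost, \emph{Phys. Rev. D} 80 (2009).

\bibitem{KR80} S. Karlin and Y. Rinott, Classes of orderings of measures and related correlation inequalities I, \emph{J. Multivariate Anal.} 10 (1980).

\bibitem{LMR} E. Lauria, M. Milam and B. C. van Rees, Perturbative RG flows in AdS: an \'etude, arXiv:2309.10031.

\bibitem{LMPQZ} M. Loparco, G. Mathys, J. Penedones, J. Qiao and X. Zhao, QFT as a set of ODEs, arXiv:2601.04310.

\bibitem{New80} C. M. Newman, Normal fluctuations and the FKG inequalities, \emph{Comm. Math. Phys.} 74 (1980).

\bibitem{OS73} K. Osterwalder and R. Schrader, Axioms for Euclidean Green's functions, \emph{Comm. Math. Phys.} 31 (1973).

\bibitem{PPTRV} M. F. Paulos, J. Penedones, J. Toledo, B. C. van Rees and P. Vieira, The S-matrix bootstrap. Part I: QFT in AdS, \emph{JHEP} 11 (2017) 133.

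\bibitem{Sim73} B. Simon, Correlation inequalities and the mass gap in $P(\phi)_2$. I, \emph{Comm. Math. Phys.} 31 (1973).

\bibitem{Zam89} A. B. Zamolodchikov, Integrals of motion and $S$-matrix of the (scaled) $T=T_c$ Ising model with magnetic field, \emph{Internat. J. Modern Phys. A} 4 (1989).

\end{thebibliography}

\end{document}
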